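\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Entire solutions of second order equations]{Bank's growth conjecture for entire solutions of second order algebraic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every entire solution, $f$, of a second order algebraic differential equation satisfies $\log M(r,f)\le\exp(r^C)$, for some $C>0$ and all large $r$. This proves, for entire functions, a conjecture of Bank which is the second order case of a conjecture of Hayman. We obtain the corresponding estimate for meromorphic solutions which take one value rarely. We use Wiman-Valiron theory to show that a faster solution would behave locally like a composite function, and we show that the inner factor would be governed by a first order equation.
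\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be meromorphic in $\C$. We say that $f$ satisfies an \emph{algebraic differential equation of order $n$} if
\[
P(z,f,f',\dots,f^{(n)})=0
\]
for some non-zero polynomial $P$ with complex coefficients. We write $T(r,f)$ for the Nevanlinna characteristic, $N(r,a,f)$ for the counting function of the $a$-points and, if $f$ is entire, $M(r,f)$ for the maximum modulus. Background can be found in \cite{HaymanBook,Laine}.

Our subject is how quickly such a function can grow. For $n=1$ the answer is given by a theorem of Gol'dberg \cite{Goldberg}: every meromorphic solution has finite order. For $n=2$ the functions $\exp(\exp(z^d))$, $d\in\mathbb N$, show that the best possible general estimate is
\begin{equation}\label{bank}
T(r,f)=O(\exp(r^C)),\quad\text{for some } C>0.
\end{equation}
A function which satisfies (\ref{bank}) is said to have \emph{finite hyper-order}. The conjecture that every meromorphic solution of a second order equation satisfies (\ref{bank}) goes back to Bank \cite{Bank}. It is the case $n=2$ of the conjecture discussed by Hayman \cite{Hayman96}, in which the exponential is iterated $n-1$ times; see also \cite{CH,CNW}. Earlier results restrict the form of the equation or the distribution of two values of $f$. As far as we know, no growth estimate of any kind has been proved for all entire solutions of second order equations.

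In this paper we prove (\ref{bank}) for all entire solutions, and more generally for meromorphic solutions which take one value rarely. Sixsmith \cite[Section 2]{Sixsmith} used Wiman-Valiron theory to show that the maximum modulus of a composite function is essentially the composite of the maximum moduli, so that growth properties can be read off from one factor. We argue in the opposite direction. We are given no factors, but we show that a solution which grows too quickly acquires them locally. It behaves like a Laurent polynomial composed with the exponential of an inner function, and it is the inner function whose growth we control.

In Section~\ref{Sgrowth} we state the main result, and describe the equation at points where both $f$ and $f'/f$ are large.

In Section~\ref{Sdiscs} we assume that (\ref{bank}) fails, and find small discs on which $f$ behaves like a function of exponential type.

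In Section~\ref{Scomp} we expand $f$ on these discs in powers of an exponential, and prove that the expansion has only finitely many terms.

In Section~\ref{Sinner} we deduce that some rational expression in $f,f',f''$ satisfies a first order equation, and we complete the proof.

Finally, in Section~\ref{Searlier}, we give an application to composite functions and compare our results with earlier work.

We use some standard facts about algebraic functions. Let $\cS$ be the Riemann surface of the logarithm, and write $z$ both for a point of $\cS$ and for its projection. Let $k$ be the field of functions which are holomorphic on $\cS$ for large $|z|$ and algebraic over $\C(z)$. By Puiseux's theorem, $k$ is algebraically closed, and each non-zero $\psi\in k$ is a convergent Laurent series in some root of $1/z$. In particular $|\psi(z)|$ is asymptotic to a constant times a power of $|z|$, and $\psi'/\psi=O(1/z)$.

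We also use the notation $\cR=k[[\eps,x]]$ and
\[
\cP(C)=\{(z,\eps,x)\in\cS\times\C^2: |z|>C,\ |\eps|<|z|^{-C},\ |x|<|z|^{-C}\},\quad\text{for } C\ge2.
\]
A series in $\cR$ is \emph{admissible} if, for some $C$, it is the Taylor series in $\eps,x$ of a holomorphic function on $\cP(C)$ of modulus at most $|z|^C$. By Cauchy's estimates, the admissible series form a ring which is closed under partial differentiation. Moreover, if $H$ is admissible and has no terms of degree less than $\nu$, then, for some $C$,
\begin{equation}\label{taylor}
|H(z,\eps,x)|\le |z|^C(|\eps|+|x|)^\nu\quad\text{on }\cP(C).
\end{equation}

\section{New results on growth}\label{Sgrowth}

In this section we state our main result and prepare for its proof.

\begin{theo}\label{main}
Let $f$ be a meromorphic function which satisfies an algebraic differential equation of order $2$. Suppose that there exist $a\in\C\cup\{\infty\}$ and $c>0$ such that $N(r,a,f)=O(\exp(r^c))$. Then $f$ satisfies (\ref{bank}).
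\end{theo}

For entire $f$ we can take $a=\infty$ and use the inequality $\log M(r,f)\le 3T(2r,f)$.

\begin{cor}\label{entire}
If $f$ is an entire function which satisfies an algebraic differential equation of order $2$, then there exists $C>0$ such that
\[
\log M(r,f)\le\exp(r^C),\quad\text{for large } r.
\]
\end{cor}

The proof begins with three lemmas. The first is a local form of the Wiman-Valiron estimates; compare \cite{Hayman74} and \cite[Lemma 2.3]{Sixsmith}. If $g$ is analytic near $z_0$, then
\begin{equation}\label{phi}
\phi(t)=\log\max\{|g(z)|:|z-z_0|=e^t\}
\end{equation}
is convex and increasing. We denote its right derivative by $\kappa(t)$.

\begin{lemma}\label{WV}
Let $g$ be analytic for $|z-z_0|\le e^{t_0+1}$, and suppose that $\phi(t_0)\ge100$ and $\kappa(t_0)\ge100$. Let $E\subset\mathbb R$ have measure at most $1/2$. Then there exist $t\in[t_0,t_0+1]\setminus E$ and a point $z$, with $|z-z_0|=e^t$ and $\log|g(z)|=\phi(t)$, such that
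\[
\kappa(t)\le\phi(t)^2,\qquad \Bigl|\frac{g'}{g}(z)\Bigr|=\kappa(t)e^{-t},\qquad
\Bigl|\Bigl(\frac{g'}{g}\Bigr)'(z)\Bigr|\le\frac{2}{\sqrt{\kappa(t)}}\Bigl|\frac{g'}{g}(z)\Bigr|^2 .
\]
\end{lemma}

\begin{proof}
The integrals of $\kappa/\phi^2$ and $\kappa'/\kappa^{3/2}$ over $[t_0,t_0+1]$ are at most $1/100$ and $1/5$. So there exists $t\in(t_0,t_0+1)\setminus E$ at which $\kappa$ is differentiable, $\kappa\le\phi^2$ and $\kappa'\le\kappa^{3/2}$. Let $z$ be a point of maximum modulus on the corresponding circle, and put $G(\tau)=\log g(z_0+(z-z_0)e^\tau)$. Then $\re G(\tau)\le\phi(t+\re\tau)$ near $0$, with equality at $0$. Comparing Taylor expansions gives $G'(0)=\kappa(t)$ and $|G''(0)|\le\kappa'(t)$. The result follows, since
\[
G'(0)=(z-z_0)(g'/g)(z)\quad\text{and}\quad G''(0)-G'(0)=(z-z_0)^2(g'/g)'(z). \qedhere
\]
\end{proof}

The second lemma is proved by the argument familiar from the Abhyankar-Jung theorem.

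\begin{lemma}\label{branches}
Let $Q\in k[Y,W,V]$ be irreducible, of positive degree in $V$, and not a multiple of $V$. Then there exist $m,q\in\mathbb N$ and $C\ge2$ with the following property. If
\[
W=\eps^{-q},\quad Y=\eps^{-qm}x^{-q},\quad (z,\eps,x)\in\cP(C),\quad \eps x\ne0,
\]
then the roots of $Q(Y,W,V)=0$ are simple, and are given by finitely many \emph{branches}
\begin{equation}\label{branch}
V=\eps^ix^jU(z,\eps,x).
\end{equation}
Here $i,j\in\mathbb Z$, $U$ is admissible, its constant term $\psi\in k$ is non-zero, and $|U/\psi-1|\le1/20$ on $\cP(C)$. Each branch is of one of the following types:
\[
\text{(a) } j\ge0,\ i\ge-q;\qquad \text{(b) } j\le0,\ i\le-2q;\qquad \text{(c) } j=0,\ -2q<i<-q.
\]
\end{lemma}

\begin{proof}
Regard $Q$ as a polynomial in $V$. Its leading coefficient, constant coefficient and discriminant are non-zero elements of $k[Y,W]$. Take $m$ greater than their degrees in $W$, and substitute $W=1/t$ and $Y=1/(t^my)$. Each of the three becomes a Laurent monomial in $t,y$, with coefficient in $k$, times a polynomial in $k[t,y]$ with constant term $1$. For large $C$, these last polynomials differ from $1$ by at most $1/2$ on the set
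\[
\{|z|>C,\ 0<|t|<|z|^{-C},\ 0<|y|<|z|^{-C}\}.
\]
So the roots form an unramified covering of this set, which is biholomorphic to the product of a half-plane and two punctured discs. Hence the roots become single-valued when we put $t=\eps^q$ and $y=x^q$, where $q=(\deg_VQ)!$.

The roots and their reciprocals are bounded by a power of $|z/(\eps x)|$. Thus each root has the form (\ref{branch}), where $U$ is holomorphic and has no zeros, even on the axes. By the maximum principle in $\eps$ and $x$, $U$ is bounded by a power of $|z|$ once $C$ has been increased. Its Taylor coefficients lie in $k$, because $U$ is algebraic over $\C(z,\eps,x)$. So $U$ is admissible, and the bound for $U/\psi$ follows from (\ref{taylor}) after a further increase of $C$.

Finally, replacing $m$ by $m+m'$ amounts to replacing $x$ by $\eps^{m'}x$, and this changes $i$ to $i+m'j$. For large $m'$, every branch with $j\neq0$ is then of type (a) or (b).
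\end{proof}

From now until the end of Section~\ref{Sinner}, we assume that $f$ satisfies the hypotheses of Theorem~\ref{main} but does not satisfy (\ref{bank}). Replacing $f$ by $1/(f-a)$ if necessary, and increasing $c$, we can assume that $f$ has at most $\exp(r^c)$ poles in $|z|\le r$, for large $r$.

Put $w=f'/f$. By Gol'dberg's theorem, $f$ satisfies no first order equation. Hence $f$ and $w$ are algebraically independent over $k$, and $w'\neq0$. The field
\[
K=k(f,f',f'')=k(f,w,w')
\]
has transcendence degree $2$ over $k$, and is closed under differentiation. Let $Q$ be an irreducible polynomial with $Q(f,w,w')=0$. Fix $m$, $q$ and $C$ as in Lemma~\ref{branches}, and fix $C_1$ such that $|z|^{-C_1}\le|U|\le|z|^{C_1}$ on $\cP(C)$ for every branch. We define $\eps$ and $x$ locally, as functions of $z$, by
\begin{equation}\label{coords}
w=\eps^{-q},\qquad f=\eps^{-qm}x^{-q}.
\end{equation}
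Whenever $(z,\eps,x)\in\cP(C)$, the value $w'(z)$ is given by one of the branches. Since the roots are simple, the branch does not change along a path on which $(z,\eps,x)$ stays in $\cP(C)$.

\begin{defn}
Let $C_0$ be a large constant. A point $z$, which is not a zero or pole of $f$, is \emph{fast} if
\begin{equation}\label{fast}
|z|\ge C_0,\qquad |w(z)|\ge|z|^{C_0}\qquad\text{and}\qquad |f(z)|\ge|w(z)|^{m+2}.
\end{equation}
A fast point is \emph{tame} if $|w'(z)|\le|z|^{C_1}|w(z)|$. An \emph{edge point} is a tame point at which $|f|=|w|^{m+2}$.
\end{defn}

\begin{lemma}\label{dichotomy}
If $C_0$ is sufficiently large, then each fast point satisfies exactly one of the following: either it is tame, and lies on a branch of type (a), or
\begin{equation}\label{steep}
|w'(z)|\ge|z|^{-C_1}|w(z)|^2.
\end{equation}
\end{lemma}

\begin{proof}
At a fast point we have $|x|\le|\eps|^2$ and $|\eps|\le|z|^{-C_0/q}$, so $(z,\eps,x)\in\cP(C)$. A branch of type (a) gives a tame point, and a branch of type (b) gives (\ref{steep}). These conclusions are incompatible if $C_0>2C_1$. It remains to show that no fast point $z_0$ lies on a branch of type (c).

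On such a branch $w'=w^pU$, where $p=-i/q\in(1,2)$. Put
\[
Z=\frac{w^{2-p}}{(2-p)\psi(z_0)},\qquad Z_0=Z(z_0).
\]
Then $|Z_0|\ge1$, since $C_0$ is large. Choose $\zeta\in\{e^{i\pi/4},e^{-i\pi/4}\}$ making an angle of at most $3\pi/4$ with $Z_0$. Follow the path $z(t)$, $t\geq0$, given by $z(0)=z_0$ and $dz/dt=\zeta/w$, for as long as $|z-z_0|\le1$ and $(z,\eps,x)\in\cP(C)$. On this path $|f|=|f(z_0)|e^{t/\sqrt2}$, and $dZ/dt=\zeta U/\psi(z_0)$ differs from $\zeta$ by at most $1/10$. Hence
\[
(|Z_0|+t)/4\le|Z|\le2(|Z_0|+t),
\]
and so $|w|$ is comparable to $|w(z_0)|(1+t/|Z_0|)^{1/(2-p)}$, with constants that depend only on $p$.

For large $C_0$, it follows that $|f|\ge|w|^{m+1}$ and $|w|\ge|z|^{C_0/2}$ on the path. Also, since $1/(2-p)>1$, the length of the path is at most a constant times $|Z_0/w(z_0)|$, and so is less than $1/2$. Thus the path is defined for all $t\ge0$ and converges to a point, which must be a pole of $f$. Near a pole $|f|$ is bounded by a power of $|w|$. On the path, however, $|f|$ grows exponentially in $t$ and $|w|$ only polynomially. This is a contradiction.
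\end{proof}

We fix such a $C_0$, and note three consequences.
\begin{itemize}
\item[(T1)] A connected set of fast points which contains a tame point consists of tame points.
\item[(T2)] Along a path of tame points in $|z|\le r$, the variation of $\log w$ is at most $r^{C_1}$ times the length of the path.
\item[(T3)] The function $w$ is bounded on each bounded set of tame points. Indeed, $w'/w\to\infty$ at each pole of $w$.
\end{itemize}
In particular, if we follow a path from a tame point for as long as it consists of fast points, then we can be stopped only by equality in one of the inequalities (\ref{fast}).

\section{Using Wiman-Valiron theory to give discs on which $f$ has exponential type}\label{Sdiscs}

In this section we find edge points near which $f$ grows at a rate comparable to $|w|$, in every direction. When a sequence $(z_n)$ is given, we suppress $n$ and write
\[
r=|z_n|,\qquad \lambda=|w(z_n)|,\qquad \ell=\log\lambda,\qquad \Delta=\{z:|z-z_n|\le\ell^2/\lambda\}.
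\]
The symbols $O$ and $o$ then refer to $n\to\infty$.

\begin{theo}\label{discs}
There is a sequence of edge points $z_n\to\infty$ such that
\begin{equation}\label{huge}
r^{C'}=o(\ell),\quad\text{for every } C'>0,
\end{equation}
$f$ is analytic on $\Delta$, and
\begin{equation}\label{type}
\log|f(z)|\le(m+4)\ell+15\lambda|z-z_n|,\quad\text{for } z\in\Delta.
\end{equation}
\end{theo}

The proof uses three further lemmas. The first is the only place where the rapid growth of $f$ is used directly.

\begin{lemma}\label{exist}
For each $C'>0$ there are tame points $z$, of arbitrarily large modulus, with $\log|w(z)|\ge|z|^{C'}$.
\end{lemma}

\begin{proof}
We can assume that $C'>c+1$. Take a large $R$ with $T(R,f)\ge\exp(R^{C'+2})$, and put $p=\exp(R^{c+1})$. Let $\Pi$ be the monic polynomial whose zeros are the poles of $f$ in $|z|\le3R$, so that $\deg\Pi\le p$. Define $\phi$ by (\ref{phi}), with $g=f\Pi$ and $z_0=0$. Then
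\[
T(R,f)\le\max\{\phi(\log R),0\}+O(p\log R),
\]
while $\log|g|\le O(p\log R)$ on a fixed circle which contains no pole of $f$. By convexity, $\kappa(\log R)\ge\exp(R^{C'+1})$.

Apply Lemma~\ref{WV} with $t_0=\log R$, taking $E$ to be the set of $t\geq t_0$ for which $e^t$ is within $1/p$ of the modulus of a zero of $\Pi$. At the resulting point $z$ we have $|\Pi'/\Pi|\le p^2$, $|(\Pi'/\Pi)'|\le p^3$ and $|\Pi|\le(6R)^p$. Writing $\kappa=\kappa(t)\ge\exp(R^{C'+1})$, we deduce that, for large $R$,
\[
\frac{\kappa}{2|z|}\le|w|\le\frac{2\kappa}{|z|},\qquad \log|f|\ge\frac{\sqrt\kappa}{2},\qquad |w'|\le\frac{3}{\sqrt\kappa}|w|^2.
\]
So $z$ is fast and (\ref{steep}) fails. Hence $z$ is tame, and $\log|w(z)|\ge|z|^{C'}$.
\end{proof}

The next lemma uses a doubling argument of the kind familiar from Zalcman's lemma; compare the proof of Gol'dberg's theorem in \cite{Bergweiler}.

\begin{lemma}\label{select}
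There is a sequence of edge points $z_n\to\infty$, satisfying (\ref{huge}), such that the disc $|z-z_n|\le3\ell^2/\lambda$ contains no pole of $f$ and no tame point with $|w|\ge5\lambda$.
\end{lemma}

\begin{proof}
Let $n$ be large, and take a tame point $z'$ with $|z'|\geq n$ and $\log|w(z')|\ge|z'|^n$. Move radially from $z'$ towards the origin for as long as the points are fast. By (T1) and (T2), these points are tame and satisfy $\log|w|\ge\frac12|z'|^n$. By (T3), their moduli tend to infinity with $n$. So we stop at an edge point $z^*$, with $\log|w(z^*)|\ge\frac12|z^*|^n$.

Put $\lambda^*=|w(z^*)|$. Suppose that there is a tame point $z''$ with $|z''-z^*|\le(\lambda^*)^{-1/2}$ and $|w(z'')|\ge4\lambda^*$. Move along the segment from $z''$ to $z^*$ for as long as the points are fast. By (T2) we have $|w|\ge2\lambda^*$ at these points, so we stop at an edge point before reaching $z^*$. Replace $z^*$ by this point, and repeat. The total displacement is less than $1$, and $\lambda^*$ is at least doubled each time, so the process ends by (T3). Thus we can assume that
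\begin{equation}\label{maximal}
|w(z)|<4\lambda^*,\quad\text{for tame $z$ with } |z-z^*|\le(\lambda^*)^{-1/2},
\end{equation}
and that $\log\lambda^*$ exceeds each fixed power of $|z^*|$ for large $n$.

It remains to avoid the poles. Follow the curve $|f|=|w|^{m+2}$ from $z^*$, for length $\frac12(\lambda^*)^{-1/2}$. By (T1) and (T2), it consists of edge points at which both $w$ and
\[
(\log f-(m+2)\log w)'=w-(m+2)w'/w
\]
are equal to $(1+o(1))w(z^*)$. So the curve is regular and its direction is almost constant. Hence it contains the centres of at least $(\lambda^*)^{1/3}$ disjoint discs of radius $(\lambda^*)^{-9/10}$. The number of poles in $|z|\le2|z^*|$ is $(\lambda^*)^{o(1)}$, so one of these discs contains no pole. We take its centre as $z_n$, and the result follows from (\ref{maximal}).
\end{proof}

We fix this sequence, together with a lift of each $z_n$ to $\cS$ and values of $\eps(z_n)$ and $x(z_n)$. After passing to a subsequence, all the points lie on the same branch (\ref{branch}), which is of type (a). The series $A=-\eps^{i+q}x^jU/q$ is admissible, and on this branch (\ref{coords}) gives
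\begin{equation}\label{system}
\eps'=\eps A(z,\eps,x),\qquad x'=-x\bigl(\eps^{-q}/q+mA(z,\eps,x)\bigr).
\end{equation}
Put
\[
\delta=\lambda^{-1/q},\qquad s=w(z_n)(z-z_n)/q,\qquad \Delta^+=\{z\in\Delta:\re s\ge-1\}.
\]
By (\ref{huge}), each fixed power of $r$, and each fixed non-zero element of $k$, has modulus $\delta^{o(1)}$ on $\Delta$.

\begin{lemma}\label{half}
For large $n$, the equations (\ref{system}) hold throughout $\Delta^+$, and there
\[
|\eps|=(1+o(1))\delta\qquad\text{and}\qquad |x|=(1+o(1))\delta^2e^{-\re s}.
\]
\end{lemma}

\begin{proof}
At the edge point $z_n$ we have $|\eps|=\delta$ and $|x|=\delta^2$. Integrate (\ref{system}) along a segment from $z_n$ in $\Delta^+$, for as long as $(z,\eps,x)\in\cP(C)$. Since $|A|$ is bounded by a power of $r$, the change in $\log\eps$ is $O(\delta^{1/2})$. Hence the change in $\log x+s$ is $O(\delta^{1/2}\ell^2)=o(1)$. These estimates prevent $(z,\eps,x)$ from leaving $\cP(C)$.
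\end{proof}

\begin{proof}[Proof of Theorem~\ref{discs}]
Only (\ref{type}) remains to be proved. Define $\phi$ by (\ref{phi}), with $g=f$ and $z_0=z_n$. The disc $|z-z_n|\le1/\lambda$ lies in $\Delta^+$, so $\phi(-\ell)<(m+3)\ell$ by Lemma~\ref{half}. We claim that
\begin{equation}\label{slope}
\kappa(t)\le\sqrt\ell+15\lambda e^t,\quad\text{if } 1\le\lambda e^t\le\ell^2 \text{ and } \phi(t)\ge(m+3)\ell.
\end{equation}
If not, then Lemma~\ref{WV} gives a point $z$, with $1/\lambda\le|z-z_n|\le3\ell^2/\lambda$, at which
\[
|f|\ge\lambda^{m+3},\qquad 5\lambda<|w|\le\lambda(\log|f|)^2,\qquad |w'|\le2\ell^{-1/4}|w|^2.
\]
For large $n$, the first two estimates show that $z$ is fast. The third, with (\ref{huge}), shows that (\ref{steep}) fails. So $z$ is tame, contrary to Lemma~\ref{select}.

Integrating (\ref{slope}) gives $\phi(t)\le(m+3)\ell+2\sqrt\ell\log\ell+15\lambda e^t$ for $\lambda e^t\le\ell^2$, and (\ref{type}) follows.
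\end{proof}

\section{Writing $f$ as a composite function}\label{Scomp}

In this section we show that near $z_n$ the function $f$ is, to all orders, a Laurent polynomial in an exponential, with slowly varying coefficients. We need a formal version of (\ref{system}) before we can state this precisely. Treat $\eps$ and $x$ as indeterminates, and define a derivation of $\cR[1/(\eps x)]$ by
\[
D=\partial_z+\eps A\,\partial_\eps-x(\eps^{-q}/q+mA)\,\partial_x .
\]
Put $F=\eps^{-qm}x^{-q}$ and $W=\eps^{-q}$. Then $F$ and $W$ are algebraically independent over $k$, $DF=WF$, and $DW$ is our branch (\ref{branch}). Hence $f\mapsto F$, $w\mapsto W$, $w'\mapsto DW$ defines a $k$-isomorphism from $K$ to $k(F,DF,D^2F)$ which takes $d/dz$ to $D$. We identify these two fields.

Let $A_0(\eps)=A(z,\eps,0)$ and $\mu(\eps)=\eps^{-q}/q+mA_0(\eps)$. The following is a normal form of the kind used in the method of averaging.

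\begin{lemma}\label{normal}
There exist $u,v\in x\cR$ such that $\eta=\eps e^u$ and $\xi=xe^v$ satisfy
\begin{equation}\label{nf}
D\eta=\eta A_0(\eta)\qquad\text{and}\qquad D\xi=-\mu(\eta)\xi.
\end{equation}
\end{lemma}

\begin{proof}
The equations (\ref{nf}) are equivalent to
\[
\eps^qDu=\eps^q\bigl(A_0(\eps e^u)-A\bigr),\qquad \eps^qDv=(1-e^{-qu})/q-m\eps^qDu.
\]
On $x\cR$, the operator $\eps^qD$ is the sum of $-x\partial_x/q$, which is bijective and preserves the order in $\eps$, and an operator which raises this order. So $\eps^qD$ is a bijection of $x\cR$ which preserves the order in $\eps$. The right-hand side of the first equation defines a map of $x\cR$ to itself which is a contraction in the $\eps$-adic metric. So this equation has a solution $u$, and the second then determines $v$.
\end{proof}

We have $\cR=k[[\eta,\xi]]$. The field $L=k((\eta))$ is closed under $D$, and
\begin{equation}\label{expansion}
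F=\sum_{j=0}^\infty c_j\xi^{j-q},\quad\text{where } c_j\in\eta^{-qm}k[[\eta]]\text{ and } c_0=\eta^{-qm}.
\end{equation}
Here $\xi$ plays the part of the exponential of the inner function $-\int\mu\,dz$. The result of this section is as follows.

\begin{theo}\label{finite}
Only finitely many of the coefficients $c_j$ in (\ref{expansion}) are non-zero.
\end{theo}

The series above may diverge, so we compare $f$ with their truncations. Let $H=\eta^{qm}\xi^qF\in k[[\eta,\xi]]$, let $H_\nu$ consist of the terms of $H$ of degree less than $\nu$, and write $H_\nu=\sum_{j<\nu}\eta^{qm}c_{j,\nu}(\eta)\xi^j$.

\begin{lemma}\label{approx}
Fix $\nu>2q+1$. For large $n$ there are analytic functions $\hat\eta$ and $\hat\xi$ on $\Delta$ such that
\begin{equation}\label{sizes}
|\hat\eta|=(1+o(1))\delta\quad\text{and}\quad|\hat\xi|=(1+o(1))\delta^2e^{-\re s}\quad\text{on }\Delta,
\end{equation}
and
\begin{equation}\label{approxeq}
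f=\sum_{j<\nu}c_{j,\nu}(\hat\eta)\hat\xi^{\,j-q}+O(\delta^{\nu-2q-1}|f|)\quad\text{on }\Delta^+.
\end{equation}
\end{lemma}

\begin{proof}
Let $u_\nu$ and $v_\nu$ consist of the terms of $u$ and $v$ of degree less than $\nu$ in $\eps,x$. Put $\eta_\nu=\eps e^{u_\nu}$ and $\xi_\nu=xe^{v_\nu}$. The three series
\[
\eps^q\Bigl(\frac{D\eta_\nu}{\eta_\nu}-A_0(\eta_\nu)\Bigr),\qquad
\eps^q\Bigl(\frac{D\xi_\nu}{\xi_\nu}+\mu(\eta_\nu)\Bigr),\qquad
\eta_\nu^{qm}\xi_\nu^qF-H_\nu(\eta_\nu,\xi_\nu)
\]
are admissible, and have no terms of degree less than $\nu$. Substitute the functions $\eps(z)$ and $x(z)$, so that $D$ becomes $d/dz$ and $F$ becomes $f$. By (\ref{taylor}) and Lemma~\ref{half}, all three expressions are $O(\delta^{\nu-1/2})$ on $\Delta^+$.

Let $\hat\eta$ and $\hat\xi$ be the solutions of $\hat\eta'=\hat\eta A_0(\hat\eta)$ and $\hat\xi'=-\mu(\hat\eta)\hat\xi$ which agree with $\eta_\nu$ and $\xi_\nu$ at $z_n$. Their initial values are $(1+O(\delta))\eps(z_n)$ and $(1+O(\delta))x(z_n)$. The integration in Lemma~\ref{half} now gives (\ref{sizes}). It is valid on the whole of $\Delta$, since $A_0$ and $\mu$ do not involve $\hat\xi$.

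The derivative of $A_0$ with respect to $\log\eta$ is bounded by a power of $r$, and that of $\mu$ is $O(\delta^{-q})$. Hence, by Gronwall's inequality and a further integration,
\[
\log(\eta_\nu/\hat\eta)=O(\delta^{\nu-q-1/2})\quad\text{and}\quad\log(\xi_\nu/\hat\xi)=O(\delta^{\nu-2q-1/2})\quad\text{on }\Delta^+.
\]
Since $H_\nu(\eta_\nu,\xi_\nu)=1+o(1)$ on $\Delta^+$, the estimate for the third expression gives (\ref{approxeq}).
\end{proof}

The next proof is a finite version of a classical fact: an entire function of exponential type cannot decay in one direction at a greater rate than it grows in the opposite direction.

\begin{proof}[Proof of Theorem~\ref{finite}]
Put $\beta=15q$. Suppose that $c_J\ne0$, where $b=J-q-1\ge\pi\beta^2$. Let $\gamma$ be the order of $c_J$ in $\eta$, and put
\[
d=\gamma+qm+2\ge2,\qquad s_0=(d-2)\ell/q.
\]
We choose first a large constant $S\ge d$, then a large $\nu$, and then a large $n$. We work in the disc $|s|\le2S\ell$, which lies in $\Delta$, and regard
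\[
g=f-\sum_{j<J}c_{j,\nu}(\hat\eta)\hat\xi^{\,j-q}
\]
as an analytic function of $s$. By (\ref{type}) and (\ref{sizes}),
\[
|f|\le\lambda^{m+4}e^{\beta|s|}\qquad\text{and}\qquad
|c_{j,\nu}(\hat\eta)\hat\xi^{\,j-q}|\le\lambda^{m+3}e^{-(j-q)\re s},\quad\text{for } j<\nu.
\]
Therefore, throughout the disc,
\begin{equation}\label{left}
\log|g|\le(m+5)\ell+\max\{\beta|s|,-b\re s\}.
\end{equation}

Since $|f|\le\lambda^{m+4+2\beta S}$, we can choose $\nu$ so that the error in (\ref{approxeq}) is smaller than any prescribed power of $1/\lambda$. Up to this error, $g$ is equal on $\Delta^+$ to the sum of the terms with $J\le j<\nu$. Hence
\begin{equation}\label{right}
\log|g|\le(m+5)\ell-(b+1)\re s,\quad\text{for }\re s\ge0.
\end{equation}
At $s_0$ we have $|\hat\xi|=(1+o(1))\delta^d$. So the term with $j=J$ has modulus $\delta^{\gamma+d(J-q)+o(1)}$, and each later term has modulus at most $\delta^{\gamma+2+d(J-q)+o(1)}$. Thus
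\begin{equation}\label{centre}
\log|g(s_0)|\ge-C_J\ell,
\end{equation}
where $C_J$ does not depend on $S$, $\nu$ or $n$.

Now apply the mean value inequality for $\log|g|$ on the circle $|s-s_0|=S\ell$, using (\ref{right}) on its right half and (\ref{left}) on its left half. We obtain
\[
\log|g(s_0)|\le(m+5)\ell+\beta s_0+\frac{S\ell}{2\pi}\Bigl(-2(b+1)+\int_{-\pi/2}^{\pi/2}\max\{\beta,b\cos\theta\}\,d\theta\Bigr).
\]
In the range of integration, the set where $b\cos\theta<\beta$ has measure at most $\pi\beta/b$. So the integral is at most $2b+\pi\beta^2/b\le2b+1$, and
\[
\log|g(s_0)|\le\Bigl(m+5+\beta d-\frac{S}{2\pi}\Bigr)\ell.
\]
This contradicts (\ref{centre}) when $S$ is large.
\end{proof}

\section{A first order equation for the inner function}\label{Sinner}

By Theorem~\ref{finite} we have $F\in L[\xi,1/\xi]$, and so $K\subset L(\xi)$. In this section we show that information about the inner function, which so far is only formal, can be recovered from $f$, $f'$ and $f''$.

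\begin{theo}\label{inner}
The field $K\cap L$ is strictly larger than $k$.
\end{theo}

We use two standard results. First, an ideal of a polynomial ring over a field has a smallest field of definition. This field is finitely generated, and an automorphism preserves the ideal if and only if it fixes this field pointwise \cite[Chapter III]{Lang}. Second, if an ideal of a Noetherian $\mathbb Q$-algebra is stable under a derivation, then so are its minimal primes \cite{Kaplansky}. The device of comparing a curve with an independent conjugate is familiar in the model theory of differential fields.

Let $y=(F,DF,D^2F)$, and let $I\subset L[Y_0,Y_1,Y_2]$ be the ideal of polynomials which vanish at $y$. Over any algebraically closed extension of $L$, this ideal defines an irreducible curve $\Gamma$, parametrised by $\xi\mapsto y(\xi)$. Since $F$ has a pole at $\xi=0$, each point of $\Gamma$ either is $y(\omega)$ for some $\omega\ne0$, or is $y(\infty)\in L^3$.

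Let $P\in k[Y_0,Y_1,Y_2]$ be irreducible with $P(y)=0$, and put $\Sigma=\partial P/\partial Y_2$. Then $\Sigma(y)\ne0$.

Since $k$ is algebraically closed, $L\otimes_kL$ is an integral domain. Let $\Omega$ be the algebraic closure of its field of fractions. The derivation $D$ extends to $L\otimes_kL$, and then uniquely to $\Omega$. We use the subscripts $1$ and $2$ for the two copies of $L$ in $\Omega$, and for the corresponding copies of other objects.

\begin{lemma}\label{meet}
If $\alpha=(\alpha_0,\alpha_1,\alpha_2)\in\Omega^3$ is an isolated point of $\Gamma_1\cap\Gamma_2$ and $\Sigma(\alpha)\ne0$, then $\alpha_0\in k$.
\end{lemma}

\begin{proof}
Extend $D$ to $\Omega[Y_0,Y_1,Y_2,1/\Sigma]$ by
\[
DY_0=Y_1,\qquad DY_1=Y_2,\qquad DY_2=-\frac1\Sigma\Bigl(\partial_zP+Y_1\frac{\partial P}{\partial Y_0}+Y_2\frac{\partial P}{\partial Y_1}\Bigr).
\]
The coordinates of $y$ satisfy the same relations. So the ideals generated by $I_1$ and by $I_2$ are stable under $D$, and hence so is their sum. The maximal ideal of $\alpha$ is a minimal prime of this sum, and so it contains $D(Y_0-\alpha_0)$. This means that $D\alpha_0=\alpha_1$.

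We claim that $\alpha_0$ is algebraic over $L_1$. This is clear if $\alpha=y_1(\infty)$, so suppose that $\alpha=y_1(\omega)$, where $\omega\in\Omega\setminus\{0\}$. By (\ref{nf}) and the chain rule,
\[
0=D\alpha_0-\alpha_1=\frac{\partial F_1}{\partial\xi}(\omega)\,(D\omega+\mu_1\omega),
\]
where $\mu_1$ is the copy of $\mu(\eta)$ in $L_1$.

Now $L\otimes_kL$ embeds in $L_2((\eta_1))$, and so $\Omega$ embeds in the field of Puiseux series in $\eta_1$ over the algebraic closure of $L_2$. In this field $D$ acts term by term, with $D\eta_1/\eta_1=A_0(\eta_1)$. Hence every logarithmic derivative has non-negative order in $\eta_1$. Since $\mu_1$ has order $-q$, we have $D\omega+\mu_1\omega\ne0$. Thus $\omega$ is a zero of the non-zero Laurent polynomial $\partial F_1/\partial\xi$, and the claim follows.

By symmetry, $\alpha_0$ is also algebraic over $L_2$. Since $L_1$ and $L_2$ are algebraically independent over $k$, we conclude that $\alpha_0\in k$.
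\end{proof}

\begin{proof}[Proof of Theorem~\ref{inner}]
Let $L_0\subset L$ be generated over $k$ by the smallest field of definition of $I$, and let $t$ be its transcendence degree over $k$. Then $L_0(y)$ has transcendence degree $t+1$ over $k$. Since it contains $K=k(y)$, we have $t\ge1$. So it is enough to prove that $L_0\subset K$.

Suppose not. Work in an algebraically closed field of infinite transcendence degree over $L(\xi)$. This field has an automorphism $\sigma$ which fixes $K$ pointwise but does not fix $L_0$ pointwise, and for which $L_0\,\sigma(L_0)(y)$ has transcendence degree $2(t-1)$ over $K$. Indeed, if $t=1$ we take a non-trivial conjugation of the finite extension $L_0(y)/K$. If $t>1$ we send a transcendence basis of $L_0(y)/K$ to new independent elements.

The irreducible curves $\Gamma$ and $\sigma(\Gamma)$ are distinct, and both contain $y$. So $y$ is algebraic over $L_0\,\sigma(L_0)$, and this field has transcendence degree $2t$ over $k$. It is therefore isomorphic to the field of fractions of $L_0\otimes_kL_0$. Hence $L_0\,\sigma(L_0)(y)$ has a $k$-embedding in $\Omega$ which takes $\Gamma$ and $\sigma(\Gamma)$ to $\Gamma_1$ and $\Gamma_2$. The image $\alpha$ of $y$ is an isolated point of $\Gamma_1\cap\Gamma_2$. It satisfies $\Sigma(\alpha)\ne0$ and $\alpha_0\notin k$, because $\Sigma(y)\neq0$ and $F\notin k$. This contradicts Lemma~\ref{meet}.
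\end{proof}

We can now complete the proof of the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\Lambda\in(K\cap L)\setminus k$. After subtracting an element of $k$ and taking the reciprocal, if necessary, we can assume that $\Lambda$ has order $-\gamma<0$ in $\eta$. Then $D\Lambda\in K\cap L$ has order at least $-\gamma$. Since $F$ is transcendental over $L$, the field $K\cap L$ has transcendence degree $1$ over $k$. So $\Lambda$ and $D\Lambda$ satisfy an irreducible polynomial relation over $k$.

We now regard $\Lambda$ as a function, that is, as an element of $k(f,w,w')$. It is meromorphic on $\cS$ for large $|z|$, and has a period in $\arg z$. It is not constant, since $\Lambda\notin k$. Apply Lemma~\ref{branches} to the relation between $\Lambda$ and $\Lambda'$, which does not involve $Y$. We obtain positive constants $R$, $C_2$, $C_3$ and $\theta$ such that, if $|z|\ge R$ and $|z|^{C_2}\le|\Lambda(z)|<\infty$, then exactly one of
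\begin{equation}\label{alt}
|\Lambda'|\le|z|^{C_3}|\Lambda|\qquad\text{and}\qquad|\Lambda'|\ge|z|^{-C_3}|\Lambda|^{1+\theta}
\end{equation}
holds. We choose $R$ so that $\Lambda$ has no pole on $|z|=R$. Then $\Lambda$ is bounded there.

Next we estimate $\Lambda$ near $z_n$. Let $d$ be a large fixed integer, and let $z_n'\in\Delta^+$ be the point at which $s=(d-2)\ell/q$. By Lemma~\ref{half}, $|\eps|=(1+o(1))\delta$ and $|x|=(1+o(1))\delta^d$ at $z_n'$. Write $\Lambda=G_1/G_2$, where $G_1,G_2\in k[f,w,w']$. Each $G_i$ is a Laurent monomial in $\eps,x$ times an admissible series. Order its terms first by the power of $x$, and then by the power of $\eps$. By Cauchy's estimates, if $d$ is large then $G_i(z_n')$ is $1+o(1)$ times the value of its first term. Since $\eta=\eps e^u$, the quotient of these two first terms is $\eps^{-\gamma}$ times a non-zero element of $k$. The same argument applies to $\Lambda'$, and so
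\[
|\Lambda(z_n')|=\delta^{-\gamma+o(1)}\qquad\text{and}\qquad|\Lambda'(z_n')|\le\delta^{-\gamma+o(1)}.
\]
Thus, for large $n$, the first alternative in (\ref{alt}) holds at $z_n'$.

Move radially from $z_n'$ towards $|z|=R$. By continuity, the first alternative persists for as long as $|z|^{C_2}\le|\Lambda|<\infty$. Meanwhile $\log|\Lambda|$ changes by at most $(r+1)^{C_3+1}$, which is $o(\ell)$ by (\ref{huge}). So $|\Lambda|=\delta^{-\gamma+o(1)}$ on the whole segment, including its end point on $|z|=R$. Since $\delta\to0$, this contradicts the boundedness of $\Lambda$ there. Hence our assumption that (\ref{bank}) fails was false.
\end{proof}

\section{Composite functions, and earlier results on second order equations}\label{Searlier}

In this section we give one application, and then describe how Theorem~\ref{main} extends what was known. Sixsmith \cite[Lemma 2.4]{Sixsmith} proved that, if $g$ and $h$ are transcendental entire functions, then
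\begin{equation}\label{six}
M(2r,g\circ h)\ge M(M(r,h),g),\quad\text{for large } r.
\end{equation}
Together with Corollary~\ref{entire}, this limits the length of a composite solution.

\begin{cor}\label{three}
Let $f_1$, $f_2$ and $f_3$ be transcendental entire functions, and suppose that $f_1$ and $f_2$ have positive lower order. Then $f_1\circ f_2\circ f_3$ satisfies no algebraic differential equation of order $2$.
\end{cor}

\begin{proof}
There exists $c>0$ such that $\log M(r,f_j)\ge r^c$, for $j=1,2$ and large $r$. Two applications of (\ref{six}) give
\[
\log\log M(4r,f_1\circ f_2\circ f_3)\ge c\,M(r,f_3)^c,\quad\text{for large } r.
\]
The right-hand side grows faster than every power of $r$, so the result follows from Corollary~\ref{entire}.
\end{proof}

The function $\exp\circ\exp$ shows that three factors cannot be replaced by two.

The closest earlier result to Theorem~\ref{main} is that of Bank \cite{Bank}, who proved (\ref{bank}) under a growth restriction on the counting functions of two distinct values. For an entire function, this is an additional hypothesis on the $a$-points for some finite $a$. Theorem~\ref{main} needs only one value, and so needs no additional hypothesis in the entire case.

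The other general results restrict the equation. Steinmetz \cite{Steinmetz} proved (\ref{bank}) when $P$ is homogeneous in $f,f',f''$, in which case $f'/f$ itself satisfies a first order equation. The function $\Lambda$ of Section~\ref{Sinner} is a substitute for $f'/f$ when there is no homogeneity. Hayman \cite{Hayman96} used Wiman-Valiron theory to show that entire solutions have finite order, provided that the terms of highest degree and weight in $P$ do not cancel. Particular equations for which these terms do cancel were studied by Chiang and Halburd \cite{CH}, and further classes of equations by Conte, Ng and Wu \cite{CNW}. Corollary~\ref{entire} places no condition on $P$.

For example, if $h$ is a non-constant polynomial, then the solutions of $f'=e^hf+1$ satisfy
\[
ff''=(f'-1)(f'+h'f).
\]
This equation is not homogeneous, and these solutions have hyper-order $\deg h$; see Zhang \cite{Zhang}. Here the part of $\Lambda$ is played by $(f'-1)/f$.

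\begin{rem}
We have not proved Bank's conjecture for all meromorphic solutions, because Theorem~\ref{discs} requires discs which are free of poles. Theorem~\ref{main} shows that a counterexample would have to satisfy $N(r,a,f)\ne O(\exp(r^c))$ for every $c>0$ and every $a\in\C\cup\{\infty\}$. Equations of order greater than $2$ are not covered by our argument.
\end{rem}

\end{document}
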